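# Mixed plectic Hodge structures on the cohomology of Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu constructed a plectic weight filtration on the complex cohomology of Hilbert modular varieties. We construct one on the real cohomology of every Shimura variety whose group is a Weil restriction from a totally real field. We show that it is part of a canonical mixed plectic Hodge structure refining Deligne's mixed Hodge structure. For Hilbert modular varieties it equals Wu's filtration.

## 1. Introduction

Let $L$ be a totally real field and $S$ its set of real places. A *mixed plectic Hodge structure* is a real vector space with a mixed Hodge structure $(W^v,F_v)$ for each $v\in S$, subject to the following condition. For $u\ne v$, every step of $W^u$, $F_u$ and $\bar F_u$ is a complex mixed Hodge substructure of the $v$-th structure. Equivalently, it is a representation of $\mathcal G^S$, where $\mathcal G$ is the Tannakian group of real mixed Hodge structures [NS2, BHK].

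The *plectic weight filtration* is $W_{\underline k}=\bigcap_vW^v_{k_v}$. Its graded pieces are pure plectic Hodge structures of weight $\underline k$. The *total* mixed Hodge structure is given by
$$W_k=\sum_{|\underline k|=k}W_{\underline k},\qquad F^p=\sum_{|\underline p|=p}\bigcap_vF_v^{p_v}.$$
The total filtration $W$ and the $F_v$ determine the $W^v$ [BHK, §4].

### Previous results

Nekovář and Scholl [NS1] predicted such structures on the cohomology of Shimura varieties of groups $\mathrm{Res}_{L/\mathbb Q}\mathbf H$. The following cases are known.

* $L^2$-cohomology, and hence the cohomology of compact Shimura varieties, has a pure plectic structure coming from $(\mathfrak g,K)$-cohomology [NS1].
* For Hilbert modular varieties, Nekovář and Scholl [NS2] constructed a mixed plectic structure by explicit computation. Davidescu and Scholl [DS] computed the extensions that occur in the cohomology.
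* Wu [Wu] used partial Frobenii at a split prime $p$ to construct a plectic weight filtration over $\mathbb C$, again for Hilbert modular varieties. He left open its independence of $p$, its compatibility with the Hodge filtrations, and the case of other groups.

Local $\ell$-adic analogues are proved in [LH]. I know of no earlier Hodge-theoretic result for general noncompact Shimura varieties.

### New results

Let $G=\mathrm{Res}_{L/\mathbb Q}G'$, with $G'$ simply connected and absolutely almost simple. Assume that the symmetric space $\mathbb D=\prod_vG_v/K_v$ is Hermitian. Let $\Gamma$ be a neat congruence subgroup and put $X=\Gamma\backslash\mathbb D$.

Let $V=\bigotimes_vV_v$, where $V_v$ is a real algebraic representation of $G_v$. We require $V_v$ to carry a Hodge structure of weight $w_v$ for which $\mathfrak g_v\otimes V_v\to V_v$ is a morphism.

Franke [Fr, Theorem 18] proved that, for a reductive group and algebraic coefficients, automorphic forms and smooth functions have the same $(\mathfrak g,K)$-cohomology. Thus $H^n(X,V)_{\mathbb C}=H^n(\mathfrak g,K;\mathcal A\otimes V)$, where $\mathcal A$ is the space of automorphic forms. Filter this complex by the number of holomorphic differentials at $v$ plus the Hodge index in $V_v$. This defines the *partial Hodge filtration* $F_v$.

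**Theorem 1.**

(a) *There are canonical real filtrations $W^v$ on $H^n(X,V)$ such that $(W^v,F_v)_{v\in S}$ is a mixed plectic Hodge structure. The map from $L^2$-cohomology is a morphism of plectic structures.*

(b) *If $V=\mathbb R$, the total mixed Hodge structure is Deligne's. This property and the $F_v$ determine the structure uniquely.*

**Theorem 2.** *Let $\mathrm{Sh}$ be any Shimura variety of neat level whose group is $\mathrm{Res}_{L/\mathbb Q}\mathbf H$. Then $H^n(\mathrm{Sh}(\mathbb C),\mathbb R)$ has a canonical Hecke-equivariant mixed plectic Hodge structure whose total structure is Deligne's.*

No hypothesis of PEL or abelian type is needed.

**Corollary 3.** *For Hilbert modular varieties, $W_{\underline k}\otimes\mathbb C$ is Wu's filtration. Hence Wu's filtration is real, is independent of $p$, and is part of a mixed plectic Hodge structure.*

For nonconstant $V$, I do not compare the total structure with Saito's.

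The proof filters automorphic forms so that each graded piece belongs to one boundary stratum (§4). This is a variant of Franke's filtration, whose relevance to weights was observed by Nair [Na]. The graded pieces have split plectic structures. An inequality between weight and degree, valid at each real place separately (§3), allows us to glue them (§§5–6). The boundary gradings follow ideas of Looijenga–Rapoport [LR] and Harris–Zucker [HZ]. The comparison with Deligne's filtration is in §7.

## 2. Gradings at the boundary

### Parabolic subgroups

We recall standard facts [AMRT, Ch. III; Pi, Ch. 4]. Let $r$ be the $\mathbb Q$-rank of $G$. The rational root system is $C_r$ or $BC_r$. Let $Q_t$, for $1\le t\le r$, be the maximal parabolic defined by the coweight $h_t=(1^t,0^{r-t})$, and put $Q_0=G$.

For $I\subset\{1,\dots,r\}$ put $P_I=\bigcap_{t\in I}Q_t=M_IN_I$ and $K_I=K\cap M_I$. We choose the base point so that the $M_I$ are stable under the Cartan involution. We put $\max\emptyset=0$, and in subscripts $I\cup0$ means $I$.

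**(P1)** The nilradical of $\mathfrak q_t$ is $\mathfrak n_t=\mathfrak v_t\oplus\mathfrak u_t$, where $h_t$ acts by $1$ and $2$ respectively. The Levi algebra is a sum of rational ideals $\mathfrak l_t\oplus\mathfrak g_t$. The *Hermitian factor* $\mathfrak g_t$ is the centralizer of $\mathfrak u_t$ and has compact centre. The $\mathfrak g_t$ decrease with $t$, while the *linear factors* $\mathfrak l_t$ and the $\mathfrak u_t$ increase. For $t=0$ we put $\mathfrak g_0=\mathfrak g$, and all other data are zero.

**(P2)** The base point determines a point $u_t$ of the homogeneous cone in $\mathfrak u_t$. It is fixed by $K\cap Q_t$, and its stabilizer in $\mathfrak l_t$ is $\mathfrak k\cap\mathfrak l_t$. There are strongly orthogonal restricted roots $\beta_i$ such that $h_t=\sum\beta_i^\vee$ and $u_t$ is a sum of nonzero root vectors for the $\beta_i$. The $\beta_i^\vee$ span a maximal split abelian subalgebra of $\mathfrak l_t$ and are permuted by its Weyl group. The centre of $\mathfrak l_{t,v}$ is $\mathbb Rh_{t,v}$.

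**(P3)** For $t<s$, the same facts hold for the parabolic $\mathfrak q_s\cap\mathfrak g_t$ of $\mathfrak g_t$, with data $h_s-h_t$ and $u_s-u_t$. Call its linear factor $\mathfrak l_{t,s}$. Its Hermitian factor is $\mathfrak g_s$ plus a compact ideal. Up to a compact ideal, $\mathfrak m_I$ is the sum of $\mathfrak g_{\max I}$ and the $\mathfrak l_{t,s}$ for consecutive $t<s$ in $I\cup\{0\}$.

All these real objects are products over $S$. For the rest of §2, and in §3, we fix a nonempty subset $A\subset S$ and take the products over $A$ only. Put $w=\sum_{v\in A}w_v$.

### The gradings

Let $B$ be an $(\mathfrak m_I,K_I)$-module, and let $\mathrm{Ind}$ denote normalized induction. Frobenius reciprocity gives
$$C(\mathrm{Ind}B):=C^*(\mathfrak g,K;\mathrm{Ind}B\otimes V)=C^*(\mathfrak p_I,K_I;B\otimes\delta_{P_I}^{1/2}\otimes V).$$
For $t\in I\cup\{0\}$ define a grading $e_t$ on this complex as follows. Covectors along $\mathfrak p_I\cap\mathfrak l_t$, $\mathfrak p_I\cap\mathfrak g_t$, $\mathfrak v_t$ and $\mathfrak u_t$ have degrees $0,1,1,2$ respectively. We grade $V$ by $w-h_t$ and put $B$ in degree $0$. The grading depends only on the structure of $\mathrm{Ind}B$ as a module induced from $Q_t$.

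Let $d_t$ be the part of the differential coming from $\mathfrak p_I\cap\mathfrak g_t$. By (P1) and (P3):

**(G)** The $e_t$ commute. The operator $d_t$ has $e_t$-degree $1$, and $d-d_t$ has $e_t$-degree $0$. For $t<j$, the operator $d_j$ has $e_t$-degree $1$.

### The Hodge filtration

Let $s=\max I$. The $SL_2$-orbit defined by $(u_s,h_s)$ has an $\mathbb R$-split limit mixed Hodge structure on $\mathfrak g$ and on $V$. Its weights are given by $-h_s$ and $w-h_s$. The element $\exp(iu_s)$ carries its Hodge filtration to the Hodge filtration at the base point.

This refines $e_s$ to a bigrading. The space $\mathfrak v_s^*$ has types $(1,0),(0,1)$, and $\mathfrak u_s^*$ has type $(1,1)$. Covectors along $\mathfrak l_s$ have type $(0,0)$. Covectors along $\mathfrak g_s$ are given their usual types $(1,0),(0,1)$. Then $d-d_s$ has type $(0,0)$. The filtration $F_0$ by the first index is homogeneous for every $e_t$.

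The element $u_t$ acts on the complex by $d\iota_{u_t}+\iota_{u_t}d$, and this operator lowers $e_t$ by $2$. So $\gamma_t=\exp(iu_t)$ is an automorphism of the complex that is trivial on cohomology. The Hodge filtration $F$ of $C(\mathrm{Ind}B)$ satisfies
$$F=\gamma_sF_0,\qquad \bar F=\gamma_s^{-1}\bar F_0.\tag{2.1}$$
Indeed, $\exp(iu_s)$ maps the common kernel of the covectors in $F_0^1$ into the antiholomorphic tangent space $F^0\mathfrak g/\mathfrak k$. Both spaces have half the dimension of the tangent space, because $\dim\mathfrak l_s/(\mathfrak k\cap\mathfrak l_s)=\dim\mathfrak u_s$.

The action of $u_s-u_t\in\mathfrak g_t$ commutes with $e_t$, so $\gamma_te_t\gamma_t^{-1}=\gamma_se_t\gamma_s^{-1}$. We call these the *conjugated gradings*. They satisfy (G), they define the same increasing filtrations as the $e_t$, and $F$ is homogeneous for them. The same holds for $\bar F$, using $\gamma_t^{-1}$.

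### The harmonic part

Call $B$ *unitary for $\mathfrak g_s$* if it is a sum of irreducible unitary $\mathfrak g_s$-modules. For such $B$, the Kuga Laplacian $\Delta$ of $d_s$ is a difference of Casimir operators of $\mathfrak g_s$. It is semisimple, and it commutes with $d$, the gradings and the $\gamma_t$.

Put $C^\circ=\ker\Delta$. This is an exact functor of $B$. On it $d_s=0$ [BW, II.3.1], so $C^\circ$ is a direct sum of subcomplexes indexed by the types $(p,q)$.

Let $d_s''$ be the $(0,1)$-part of $d_s$. By the Kähler identities [Zu], $2\Delta^{-1}(d_s'')^*$ is a contracting homotopy for $d_s$ on the image of $\Delta$, and it preserves $F_0$. Put
$$\tau^t_kC=C_{e_t<k}\oplus\ker(d_t|C_{e_t=k})=\{x: x,dx\in C_{e_t\le k}\}.$$
It follows that
$$F^pC^\circ_{e_s\le k}\hookrightarrow F^p\tau^s_kC\quad\text{has a $d_s$-acyclic complement.}\tag{2.2}$$

## 3. Two lemmas on real groups

For an irreducible Harish-Chandra module $\pi$, let $\nu_\pi$ be the real part of its Langlands parameter. It is a linear form on a maximal split abelian subalgebra, defined up to the Weyl group. We use two standard facts [BW, Ch. IV; Kn, Ch. VIII].

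**(L1)** The constituents of $\mathrm{Ind}\,\pi$ have parameters in the convex hull of the Weyl orbit of $\nu_\pi$. In a standard module, all constituents other than the Langlands quotient have strictly shorter parameter.

**(L2)** Let $x$ be a split element defining a parabolic with nilradical $\mathfrak n$. The eigenvalues of $x$ on the normalized $\mathfrak n$-coinvariants of $\pi$ have real part at least the minimum of $\nu(x)$ over the Weyl conjugates $\nu$ of $\nu_\pi$.

Call an $\mathfrak l_{t,s}$-module *positive* if it is a union of Harish-Chandra modules of finite length, all of whose constituents satisfy $\nu_\pi(\beta_i^\vee)>0$ for every $\beta_i^\vee\in\mathfrak l_{t,s}$. Call an $\mathfrak m_I$-module positive if it is positive for each factor $\mathfrak l_{t,s}$. Positivity passes to subquotients. By (L1), it is preserved by induction from $M_J$ to $M_I$ when $\max I=\max J$.

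Let $\mathfrak t\oplus\mathfrak a$ be a Cartan subalgebra of $\mathfrak l_{t,s}$ with $\mathfrak t\subset\mathfrak k$ and with $\mathfrak a$ in the span of the $\beta_i^\vee$. Extend it to a Cartan subalgebra $\mathfrak h$ of $\mathfrak m_I$. The orthogonal complement of $\mathfrak a$ in $\mathfrak h$ centralizes $u_s-u_t$. Therefore:

**(R)** Each $\beta_i|_{\mathfrak a}$, extended by zero, is a root of $\mathfrak h$. The element $u_s-u_t$ is a sum of root vectors for these roots.

**Lemma 4.** *Let $\pi$ be an irreducible $\mathfrak m_{I,v}$-module whose infinitesimal character is regular and integral for $\mathfrak g_v$. Let $\mathfrak l=\mathfrak l_{t,s,v}$ be a factor of $\mathfrak m_{I,v}$. Suppose that $\pi$ is unitary for $[\mathfrak l,\mathfrak l]$ and that $h_{s,v}-h_{t,v}$ acts with nonnegative real part. Then $\pi$ is positive for $\mathfrak l$.*

*Proof.* An irreducible unitary module with regular integral infinitesimal character is an $A_{\mathfrak q}(\xi)$ [SR]. Apply this to $[\mathfrak l,\mathfrak l]$. Let $\mathfrak c\subset\mathfrak l$ be the real Levi algebra of $\mathfrak q$ together with the centre of $\mathfrak l$. Let $\mathfrak t\oplus\mathfrak a$ be a maximally split Cartan subalgebra of $\mathfrak c$, placed as in (R).

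By [VZ, Theorem 6.16], the infinitesimal character can be written $\Lambda=\Lambda_0+\rho_{\mathfrak c}$ with $\nu_\pi=\Lambda|_{\mathfrak a}$. Here $\Lambda_0$ is orthogonal to the roots of $\mathfrak c$, and $\Lambda_0|_{\mathfrak a}$ is the central exponent. By hypothesis the central exponent is a nonnegative multiple of $\sum\beta_i$.

The simple coroots of $\mathfrak c$ take the value $1$ on $\Lambda$. Since $\Lambda$ is regular and integral, they are simple for the chamber of $\mathfrak g_v$ containing $\Lambda$. So for a root $\beta$ outside $\mathfrak c$, the sign of $\langle y\Lambda,\beta\rangle$ does not depend on $y\in W(\mathfrak c_{\mathbb C})$. Averaging over $y$ shows that $\langle\Lambda_0,\beta\rangle$ is nonzero and has this sign.

Take $\beta=\beta_i|_{\mathfrak a}$. Then $\langle\Lambda_0,\beta\rangle\ge0$, and hence $\langle\nu_\pi,\beta_i\rangle=\langle\Lambda,\beta\rangle>0$. ∎

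**Lemma 5.** *Let $t<s$ be the two largest elements of $I\cup\{0\}$. Let $B$ be unitary for $\mathfrak g_s$ and positive for $\mathfrak l_{t,s}$. Then the $d_t$-cohomology of $C^\circ(\mathrm{Ind}B)$ vanishes where $e_s<e_t$.*

*It also vanishes where $e_s=e_t$, provided that some central $z\in\mathfrak l_{t,s}$ has the property that $z-c$ is surjective on $B$ for all $c\in\mathbb C$.*

*Proof.* With the differential $d_t$, the complex is a direct summand of a sum of analogous complexes for $\mathfrak g_t$. Their coefficients are the constituents of $V\otimes\bigwedge^*\mathfrak n_t^*$. So we may assume that $t=0$, that the compact groups are connected, and that $V_{\mathbb C}$ is irreducible. We drop the index $s$ from $\mathfrak l,\mathfrak n,\mathfrak v,\mathfrak u,u,h$. We must show that a nonzero class of degree $n$ has $e_s\ge n+w$.

By dévissage we may take $B$ irreducible. By (L1) and induction on the length of the parameter, we may instead take $B=\pi\otimes J$. Here $\pi$ is an irreducible unitary $\mathfrak g_s$-module. The module $J$ is induced from a cuspidal parabolic $\mathfrak m'\oplus\mathfrak a\oplus\mathfrak n'$ of $\mathfrak l$, with a limit of discrete series on $\mathfrak m'$ and an exponent $\nu$ whose real part is positive on all $\beta_i^\vee$.

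Let $\Lambda$ be the infinitesimal character, on a Cartan subalgebra as in (R). If the cohomology is nonzero, $\Lambda$ is the infinitesimal character of $V^*$. It is then regular, so the representation of $\mathfrak m'$ is a discrete series. Let $\mathfrak b$ be the Borel subalgebra for which $\Lambda$ is dominant. By (R), $u\in[\mathfrak b,\mathfrak b]$.

By Kostant's theorem and [BW, III.3.3], only one constituent of $H^*(\mathfrak n'\oplus\mathfrak n,V)$ contributes. It has degree $\dim\mathfrak b\cap(\mathfrak n'\oplus\mathfrak n)$, and $-h$ acts on it by
$$a=(\Lambda-\rho_{\mathfrak b})(h)+\dim\mathfrak b\cap\mathfrak v+2\dim\mathfrak b\cap\mathfrak u.$$
The discrete series has cohomology only in the middle degree $q$ [BW, II.5.3]. So a class of $\mathfrak g_s$-degree $i$ satisfies
$$e_s=w+a+i,\qquad n\le i+\dim\mathfrak b\cap\mathfrak n+j,\qquad j:=q+\dim\mathfrak a+\dim\mathfrak b\cap\mathfrak n'.$$
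Hence
$$e_s-n-w\ \ge\ (\Lambda-\rho_{\mathfrak b})(h)+\bigl(\dim\mathfrak b\cap\mathfrak u-j\bigr).$$

The first term is nonnegative by $\mathfrak{sl}_2$-theory, since $u$ kills the $\mathfrak b$-highest vector of $V^*$. For the second term, $j$ is the dimension of the image of $\mathfrak b\cap(\mathfrak m'\oplus\mathfrak a\oplus\mathfrak n')$ in $\mathfrak l/(\mathfrak k\cap\mathfrak l)$. By (P2), the map $x\mapsto[x,u]$ injects this image into $\mathfrak b\cap\mathfrak u$. This proves the first assertion.

It follows that the cohomology at $e_s=e_t$ is a right exact functor of $B$. By Cartan's homotopy formula it is killed by $f(z)$, for some nonzero polynomial $f$. If $f(z)$ is surjective on $B$, this cohomology must vanish. ∎

## 4. The level filtration on automorphic forms

A *diagram over $A'\subset S$* is a family of $(\mathfrak g_{A'},K_{A'})$-modules $D_I=\mathrm{Ind}_{P_I}B_I$ with transitive maps $D_I\to D_J$ for $I\subset J$. These maps must be induced from maps $B_I\to\mathrm{Ind}^{M_I}_{P_J\cap M_I}B_J$. Morphisms of diagrams are induced from maps of the $B_I$. We write $D^J$ for the diagram $I\mapsto D_{I\cup J}$.

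A diagram is *pure of level $s$* if the following conditions hold.

1. $D_I=0$ for $\max I>s$, and every map $D_I\to D_{I\cup s}$ is bijective.
2. For $\max I=s$, the module $B_I$ is positive and is unitary for $\mathfrak g_s$.

Such a diagram is *divisible* if $h_{s,v}-h_{t,v}-c$ is surjective on $B_I$ whenever $\max I=s$, $t\in I\cup\{0\}$, $t<s$, $v\in A'$ and $c\in\mathbb C$. Purity and divisibility pass from $D$ to $D^J$.

An *admissible* diagram is one with a filtration $D_{\le0}\subset\dots\subset D_{\le r}=D$ such that each $\mathrm{gr}_sD$ is pure of level $s$ and divisible.

Let $\mathcal A_I$ be the space of automorphic forms on $N_I(\mathbb A)M_I(\mathbb Q)\backslash G(\mathbb A)$ of the level defined by $\Gamma$. With the constant term maps, these spaces form a diagram over $S$.

By an *exponent* of a form we mean the real part $\nu$ of a normalized cuspidal exponent along some $P_J$. Write $\nu(h_{t,v})=\nu_1+\dots+\nu_t$, which does not depend on $v$. The sequence $(\nu_i)$ is constant on the blocks of $J$ and is zero after $\max J$. We use the following facts [MW, I.3–I.4, III.2–III.3; FS, Theorem 1.4].

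* A form is determined by its cuspidal components.
* $\mathcal A_I$ is the direct sum of its parts with given $M_I$-cuspidal support.
* A form is square-integrable modulo the centre exactly when each of its exponents, along any $P_J$, is negative on the fundamental coweights belonging to $J$.

The *level* of $\nu$ is the largest $s\ge0$ with $\nu_1,\dots,\nu_s>0$. It lies in $J\cup\{0\}$. The condition "level $\ge\max I$" is invariant under the Weyl group of $M_I$.

Let $D_I\subset\mathcal A_I$ be the direct summand on which all exponents have level at least $\max I$, and on which the generalized infinitesimal characters are those of $V^*$. The complementary summands form a subdiagram, so $D$ is a quotient diagram of $(\mathcal A_I)$. It has a real structure. By Franke's theorem and Wigner's lemma, $C(D_\emptyset)$ computes $H^*(X,V)_{\mathbb C}$.

Let $D_{\le s}\subset D$ consist of the forms all of whose exponents have level at most $s$.

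**Proposition 6.** *The diagram $D$ is admissible, and $(D_{\le0})_\emptyset$ is the space of square-integrable forms in $D_\emptyset$.*

*Proof.* **Condition 1.** The vanishing is clear. Let $t=\max I<s$. The map $(D_{\le s})_I\to(D_{\le s})_{I\cup s}$ retains exactly the cuspidal components of level $s$. So its kernel is $(D_{\le s-1})_I$.

For surjectivity, take $f$ in the target. Form the Eisenstein series $E(f,z)$ from $P_{I\cup s}$ to $P_I$, adding $z$ to the coordinates $t+1,\dots,s$ of the exponents. It continues meromorphically in $z$ for any automorphic form $f$ [BL]. Its cuspidal components are obtained from those of $f$ by intertwining operators. These operators are indexed by minimal representatives $y\in W(M_I)/W(M_{I\cup s})$, and $y=1$ gives the components of the twist of $f$ [BL].

Let $\phi$ be the constant Laurent coefficient at $z=0$. Its exponents have the form $y\nu$, with $\nu$ an exponent of $f$. After the first $t$ entries, $y\nu$ is a shuffle of
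$$(\nu_{t+1},\dots,\nu_a),\qquad(-\nu_s,\dots,-\nu_{a+1}),\qquad(\nu_{s+1},\dots,\nu_r)$$
for some $a$ with $t\le a\le s$. The second and third sequences, if nonempty, begin with a nonpositive entry. So the level of $y\nu$ lies between $t$ and $s$, and it equals $s$ only for $y=1$. Thus $\phi\in(D_{\le s})_I$ maps to $f$.

**Positivity.** Let $\max I=s$, and write $(D_{\le s})_I=\mathrm{Ind}B$. Cuspidal components embed $B$ in a sum of modules induced from $\sigma\otimes e^\nu\otimes(\text{polynomials})$. Here $\sigma$ is unitary cuspidal and $\nu_1,\dots,\nu_s>0$. Lemma 4 and (L1) show that $B$ is positive.

**Unitarity.** It suffices to show that each $\phi\in B$ is square-integrable along the Hermitian factor. Suppose that it is not. Then some exponent $\nu$ along $P_J$ and some $t\in J$ with $t>s$ satisfy $\nu_{s+1}+\dots+\nu_t\ge0$.

Choose such a pair for which the mean $\lambda$ of $\nu_{s+1},\dots,\nu_t$ is maximal, and among these choose $t$ minimal. Let $\psi\ne0$ be the part of the constant term of $\phi$ along $P_{I\cup t}$ on which this mean equals $\lambda$. Every exponent $\nu'$ of $\psi$, along $P_{J'}$ say, satisfies
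$$\nu'_{s+1}+\dots+\nu'_j<(j-s)\lambda\qquad(j\in J',\ s<j<t).$$
Hence $\psi$ is square-integrable along the derived group of $\mathfrak l_{s,t}$. Since $\lambda\ge0$, Lemma 4 shows that $\psi$ generates a positive $\mathfrak l_{s,t}$-module.

Let $j$ be the first element of $J$ after $s$. By (L2), $\nu(h_j-h_s)>0$, and so $\nu_{s+1}>0$. This contradicts the fact that $\nu$ has level $s$.

For $s=0$, the converse also holds: exponents of square-integrable forms have level $0$.

**Divisibility.** The operator $z=h_{s,v}-h_{t,v}$ is locally finite on $B$. The space $B$ is stable under multiplication by $\log|\chi|$ for every rational character $\chi$ of $M_I$. A suitable multiple $y$ of such a multiplication operator satisfies $[z,y]=1$. Hence every $z-c$ is surjective. ∎

## 5. The weight filtrations

### Definition

A *graded diagram* is a family of bounded complexes $T_I$ with transitive maps $T_I\to T_J$. Each $T_I$ must carry finite gradings $e_t$, for $t\in I\cup\{0\}$, which satisfy (G) and are preserved by the maps. For example, a diagram $D$ gives a graded diagram $C_A(D)$ by §2.

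We want a cochain to have weight at most $k$ when its constant term along each $Q_t$ lies in $\tau_k^t$ up to a specified homotopy. To record the homotopies, put
$$(\mathrm{Cyl}_tT)_I=T_I\oplus T_{I\cup t}[-1]\oplus T_{I\cup t},\qquad d(a,b,c)=(da,\ c-\bar a-db,\ dc),$$
where $\bar a$ is the image of $a$. The map $a\mapsto(a,0,\bar a)$ is a quasi-isomorphism. We call the quotient given by $c$ the *end* of the cylinder.

Apply $\mathrm{Cyl}_t$ once for each pair $(t,v)$ with $1\le t\le r$ and $v\in A$, and evaluate at $I=\emptyset$. Call the result $\mathcal C=\mathcal C_A(T)$. It is quasi-isomorphic to $T_\emptyset$.

Let $\mathcal C^t$ be the quotient obtained by passing to the end of every cylinder in direction $t$. Put $\mathcal C^0=\mathcal C$, and define $\mathcal C^{t,j}$ similarly. Grade $\mathcal C^t$ by $e_t$ plus the number of shifts $[-1]$ in directions greater than $t$. We still call this grading $e_t$. Property (G) continues to hold, and $d_t$ now includes the cylinder differentials in directions greater than $t$.

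Fix $k$. *Condition $t$* on an element of $\mathcal C$ says that its image lies in $\tau_k^t\mathcal C^t$. Let $W^{(t)}$ be the subcomplex defined by the conditions $j\ge t$, and put
$$W_k^A(T)=W^{(0)}.$$

Let $Y_t\subset\mathcal C^t$ be defined by the conditions $j>t$. These conditions are imposed separately on each summand of the cylinders in directions at most $t$. This has two consequences. First, $W^{(t+1)}\to Y_t$ has a natural termwise splitting, so there is an exact sequence
$$0\to W^{(t)}\to W^{(t+1)}\to Y_t/\tau^t_kY_t\to0.\tag{5.1}$$
Second, $Y_t$ is an iterated cylinder in the directions less than $t$. Let $Y'_t$ be the complex obtained by omitting those cylinders. It involves only the $T_I$ with $\min I=t$ when $t\ge1$, and
$$Y'_t/\tau^t_kY'_t\to Y_t/\tau_k^tY_t\quad\text{is a quasi-isomorphism.}\tag{5.2}$$

### Exactness

Now let $D$ be any diagram over $A'\supset A$. With the conjugated gradings, $F^pC_A(D)$ is a graded diagram. Put
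$$\Phi^{(t)}(D)_I=W^{(t)}\bigl(F^pC_A(D^I)\bigr),\qquad\Phi=\Phi^{(0)}=F^p\cap W^A_k.$$
These are complexes of diagrams over $A'\setminus A$. For $D$ pure of level $s$, also put
$$\Phi^\circ(D)_I=F^pC_A^\circ(D_{I\cup s})_{e_s\le k}.$$
Everything below holds equally with $\bar F$ in place of $F$.

**Proposition 7.**

(a) *The terms of $\Phi$, $\Phi^{(s)}$ and $\Phi^\circ$ are exact functors from pure diagrams of level $s$ to pure diagrams of level $s$. The inclusions $\Phi\to\Phi^{(s)}\leftarrow\Phi^\circ$ are quasi-isomorphisms.*

(b) *If $D$ is admissible, then each term of $\Phi(D)$, filtered by the $\Phi(D_{\le s})$, is admissible. Moreover $\mathrm{gr}_s\Phi(D)=\Phi(\mathrm{gr}_sD)$.*

*Proof.* Write $H^e(Y_t)$ for the $d_t$-cohomology in $e_t$-degree $e$. We first prove the following claim.

*If $D$ is pure of level $s$ and $t<s$, then $H^e(Y_t(D))=0$ for $e>k$. If $D$ is divisible, this also holds for $e=k$.*

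We use descending induction on $t$. For $t<j<s$, the complex $Y_j/\tau_k^jY_j$ is $d_j$-acyclic by induction. The same holds for its direct summand lying over the end $\mathcal C^t$. By (G), that summand is then $d_t$-acyclic. Using the analogue of (5.1) on $\mathcal C^t$, we may therefore drop the conditions $t+1,\dots,s-1$ without changing $H^*(Y_t)$. The conditions $j>s$ are empty.

The map $\mathcal C^t\to\mathcal C^{t,s}$ has $d_t$-acyclic kernel, because $D_I=D_{I\cup s}$. After contracting the cylinders in the directions between $t$ and $s$, we are left with a direct sum of complexes
$$\bigl(F^p\tau_k^sC_A(D_{I\cup t\cup s}),\,d_t\bigr),\qquad I\subset\{1,\dots,t-1\}.$$
The claim now follows from (2.1), (2.2) and Lemma 5.

By the claim and (5.1), $\Phi\to\Phi^{(s)}$ is a quasi-isomorphism. The same contraction of cylinders, together with (2.2), shows that $\Phi^\circ\to\Phi^{(s)}$ is one too. The functor $\Phi^\circ$ is exact by §2.

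Next consider exact sequences $0\to D'\to D\to D''\to0$ of two kinds:

1. All three diagrams are pure of level $s$.
2. $D$ is admissible and $D'=D_{\le s}$.

We show by descending induction on $t$ that $\Phi^{(t)}$ is exact on both kinds. This is clear for $t=r+1$. If $\Phi^{(t+1)}$ is exact, then so is its termwise summand $Y_t$. By (5.1), it suffices to show that $\tau_k^tY_t$ is exact. This is equivalent to the vanishing of the connecting map
$$H^k(Y_t(D''))\to H^{k+1}(Y_t(D')).$$

For $t>s$ we have $Y_t(D')=0$. For sequences of the first kind with $t<s$, the target vanishes by the claim. For the first kind with $t=s$, the cohomology of $Y_s$ is its harmonic part, which is an exact functor. For the second kind with $t\le s$, all graded pieces of $D''$ are divisible of level greater than $t$. The source then vanishes by the claim and the exactness of $Y_t$.

The terms of $\Phi(D)$, $\Phi^{(s)}(D)$ and $\Phi^\circ(D)$ are subdiagrams of finite sums of terms of the $C_A(D^J)$. Positivity and unitarity at the places of $A'\setminus A$ are therefore inherited. Condition 1 of purity is inherited because $D^I=D^{I\cup s}$.

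Finally, let $D$ be divisible and let $v\in A'\setminus A$. Then $h_{s,v}-h_{t,v}-c$ is a surjective endomorphism of $D^{\{t,s\}}$ with pure kernel. By (a), it remains surjective after applying $\Phi$. So divisibility is inherited as well. ∎

## 6. Proof of Theorem 1(a)

Let $D$ be the diagram of Proposition 6, and partition $S$ into blocks $A$. We need two partitions: the one into single places, and the one with the single block $S$.

The complex $\mathcal C_S(C_S(D))$ is obtained by applying the functors $\mathcal C_AC_A$ in succession. So it carries filtrations $W^A$, $F_A$ and $\bar F_A$ for every block, and $W^A$ is real. We give cohomology the image filtrations. We do the same for each subquotient $E=D_{\le b}/D_{<a}$, and write $H^n(E)$ for its cohomology.

For each block choose $\Phi_A=W^A_{k_A}\cap F_A^{p_A}$ or $\Phi_A=W^A_{k_A}\cap\bar F_A^{p_A}$. Put $\Psi=\bigcap_A\Phi_A$. On complexes, $\Psi$ is the composite of the functors $\Phi_A$. Applying Proposition 7(b) repeatedly shows that $\Psi$ is exact on the level filtration.

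The functor $\Psi$ is also exact on mixed plectic Hodge structures. Indeed, the projectors of a Deligne splitting for one block preserve the filtrations of all other blocks. So the Deligne splittings for the different blocks commute, and $\Psi$ is a functorial direct summand. This argument needs finite filtrations but not finite dimension.

We prove the following by induction on $b-a$.

**(∗)** *$H^n(E)$ is a mixed plectic Hodge structure indexed by the blocks. For every $\Psi$, the map $H^n(\Psi E)\to H^n(E)$ is injective with image $\Psi H^n(E)$.*

First let $E$ be pure. By Proposition 7(a), we may replace each $\Phi_A$ by $\Phi_A^\circ$. The complex that is harmonic for all blocks is a direct sum of subcomplexes indexed by the types $(p_A,q_A)_A$. Complex conjugation exchanges $p_A$ and $q_A$. The automorphisms in (2.1) are trivial on cohomology. Hence $H^n(E)$ is a direct sum of pure plectic structures, and (∗) holds.

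In general, take an exact sequence $0\to E'\to E\to E''\to0$ from the level filtration. The connecting maps preserve all the filtrations, so they are morphisms of plectic structures. We obtain an exact sequence
$$0\to M'\to H^n(E)\to M''\to0,$$
where the cokernel $M'$ and the kernel $M''$ are mixed plectic structures. The induction hypothesis and the exactness of $\Psi$ give exact sequences
$$0\to\Psi M'\to H^n(\Psi E)\to\Psi M''\to0.\tag{6.1}$$

Thus $H^n(\Psi E)$ injects into $H^n(E)$. Taking $\Psi$ to be a single filtration step shows that each filtration of $H^n(E)$ induces the given ones on $M'$ and $M''$. So $\Psi H^n(E)$ meets $M'$ in $\Psi M'$ and maps into $\Psi M''$. By (6.1), it equals $H^n(\Psi E)$.

An extension of mixed Hodge structures that is exact on every $W_k\cap F^p$ and every $W_k\cap\bar F^p$ is again a mixed Hodge structure. By (6.1), this applies to $H^n(E)$ for each block $A$. It also applies to each step of a filtration belonging to another block. This proves (∗).

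Taking $E=D$ and the partition into single places gives the required mixed plectic structure. The cohomology of $D_{\le0}$ is $L^2$-cohomology [BC], with its usual plectic structure. Its map to $H^n(X,V)$ is therefore a morphism.

**Canonicity.** An element of $C(\mathcal A_I)$ is a $\Gamma$-equivariant family of $N_P(\mathbb R)$-invariant forms on $\mathbb D$, indexed by the rational parabolics $P$ of type $I$. At a point of $\mathbb D$, the gradings are defined by the Levi subgroup of $P$ stable under the Cartan involution at that point. Levels of exponents are also intrinsic.

So the construction depends on no choices. It commutes with pullback and trace under changes of $\Gamma$, and with $G(\mathbb Q)$. For $V=\mathbb R$ it also commutes with $G^{\mathrm{ad}}(\mathbb Q)^+$. ∎

**The total structure.** The partition with one block gives a mixed Hodge structure $(W^S,F_S)$. On the complex, the definitions give
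$$\bigcap_vW^v_{k_v}\subset W^S_{|\underline k|},\qquad\bigcap_vF_v^{p_v}\subset F_S^{|\underline p|}.$$
A bijective morphism of mixed Hodge structures is an isomorphism. Hence the total structure is $(W^S,F_S)$.

## 7. Proof of Theorem 1(b)

Throughout this section $A=S$.

### Passing to smooth forms

Let $\Omega$ be the graded diagram defined like $C(\mathcal A)$, but with all smooth forms.

Let $Q$ be a rational maximal parabolic of type $t$, with cone $C_Q\subset\mathfrak u_Q$. The image $\Delta_Q$ of $\Gamma\cap Q$ in $GL(\mathfrak u_Q)$ acts freely and properly on $C_Q$. The symmetric space of the Levi quotient is the product of $C_Q$ and the boundary domain. The definitions therefore give
$$Y'_t(\Omega)=\bigoplus_{Q\bmod\Gamma}\Omega^*(C_Q;\mathcal F_Q)^{\Delta_Q}.\tag{7.1}$$
Here $(\mathcal F_Q,d_t)$ is the complex $W^{(1)}(\Omega)$ for the Hermitian factor of $Q$, with coefficients $\bigwedge^*\mathfrak n_Q^*\otimes V$. It is a complex of Fréchet spaces.

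**Lemma 8.** *For every $t$, the map $W^{(t)}(C(\mathcal A))\to W^{(t)}(\Omega)$ is a quasi-isomorphism, and the cohomology is finite-dimensional.*

*Proof.* We prove this for $G$ and all its Hermitian factors, with arbitrary coefficients. We use induction on the rational rank, and then descending induction on $t$. For $t=r+1$ it is Franke's theorem.

Let $1\le t\le r$. By (5.1) and (5.2), it suffices to compare the complexes $Y_t'/\tau_k^tY'_t$. We may pass to a subgroup of finite index that is a product of congruence subgroups of the linear and Hermitian factors.

By induction, $\mathcal F_Q$ has finite-dimensional cohomology, equal to that of its automorphic version. Its differential therefore has closed range. Taking smooth forms with values in a Fréchet space is an exact functor. So the $d_t$-cohomology of (7.1) consists of smooth forms with values in $H^*(\mathcal F_Q)$.

On the automorphic side, it consists of automorphic forms on the linear factor with the same coefficients. These coefficients are algebraic representations of the linear factor. Franke's theorem for that factor now gives the comparison, and finiteness, in each $e_t$-degree.

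For $t=0$, the complex $W^{(0)}$ is an ordinary truncation of $W^{(1)}$. ∎

### The toroidal diagram

Now let $V=\mathbb R$. Choose a smooth projective toroidal compactification $j:X\hookrightarrow\bar X$ with normal crossings boundary. Let $\Sigma$ be its $\Gamma$-set of cones, including $0$. Fix $k\ge n$ and put $m=k-n$. Deligne's weight filtration is [De, 3.1–3.2]
$$W_k^{\mathrm{Del}}H^n(X,\mathbb C)=\operatorname{im}\bigl(H^n(\bar X,\tau_{\le m}Rj_*\mathbb C)\to H^n(X,\mathbb C)\bigr).$$

The span $\langle\sigma\rangle$ of a cone acts on $\mathbb D$ by commuting vector fields. Call a form *$\sigma$-small* if it is invariant under these fields and is killed by any $m+1$ contractions with them. The $\sigma$-small forms make up a subcomplex, which shrinks as $\sigma$ grows.

For a maximal parabolic $Q$, let $\Sigma_Q$ be the fan on the rational closure of $C_Q$. For a proper parabolic $P$, put $\Sigma_P=\Sigma_Q$, where $Q\supset P$ is the maximal parabolic of smallest type. Put $\Sigma_G=\Sigma$. The group $N_P$ fixes the cones of $\Sigma_P$ pointwise.

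Let $T_I$ consist of the $\Gamma$-equivariant families $(\phi_{P,\underline\sigma})$ such that:

* $P$ has type $I$;
* $\underline\sigma=(\sigma_0\subsetneq\dots\subsetneq\sigma_l)$ is a chain in $\Sigma_P$;
* $\phi_{P,\underline\sigma}$ is an $N_P(\mathbb R)$-invariant $\sigma_0$-small form on $\mathbb D$.

The differential is the total differential formed from $d$ and the simplicial differential $\delta$. The transition maps restrict the set of chains and take constant terms. We grade the forms by the $e_t$ and give $\delta$ degree $0$. Then $T$ is a graded diagram. Taking the component $\underline\sigma=(0)$ gives a morphism $T\to\Omega$.

**Lemma 9.** *The image of $H^n(T_\emptyset)$ in $H^n(X,\mathbb C)$ is $W_k^{\mathrm{Del}}$.*

*Proof.* Let $\mathcal E$ be the sheaf on $\bar X$ of smooth forms on $X$ that are $\rho$-small near each point of the stratum of each cone $\rho$. It is fine, since partitions of unity can be built from locally torus-invariant functions.

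Near a point of type $\rho$, the space $X$ is the product of a compact torus and a contractible manifold. The $\rho$-small forms on it have cohomology $\bigwedge^{\le m}\langle\rho\rangle^*$. Hence $\mathcal E\simeq\tau_{\le m}Rj_*\mathbb C$.

For a chain $\underline\sigma$, let $\Gamma_{\underline\sigma}$ be its stabilizer. Let $X_{\underline\sigma}$ be the partial compactification of $\Gamma_{\underline\sigma}\backslash\mathbb D$ along $\sigma_0$ and its faces. The maps $X_{\underline\sigma}\to\bar X$ are local isomorphisms [AMRT, Ch. III].

As $\underline\sigma$ varies modulo $\Gamma$, these spaces form a semisimplicial space over $\bar X$. Its fibre over a point of type $\rho$ is the nerve of $\{\sigma:\sigma\supset\rho\}$, which is contractible. So the total complex of the spaces $\Gamma(X_{\underline\sigma},\mathcal E)$ computes $H^*(\bar X,\mathcal E)$.

It remains to check that the $\sigma_0$-small forms compute $H^*(X_{\underline\sigma},\mathcal E)$. Project $X_{\underline\sigma}$ to its closed stratum. Both complexes are fine over this stratum, so we may work over a small ball $U$ in it.

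The preimage of $U$ is open in $U\times\mathbb C^{\dim\sigma_0}$ and is stable under multiplication by the closed unit polydisc. Its intersections with the coordinate subspaces are therefore contractible. The complement of the coordinate hyperplanes is a torus times a contractible manifold. Both cohomologies are thus $\bigwedge^{\le m}\langle\sigma_0\rangle^*$, with basis the products of angular forms. ∎

**Lemma 10.** *The map $H^n(W_k^S(T))\to H^n(T_\emptyset)$ is surjective.*

*Proof.* By (5.1) and (5.2), it suffices to show that $Y'_t/\tau_k^tY'_t$ has no cohomology in degree $n$, for each $t$. For $t=0$ this holds because $k\ge n$ and the total degree is at least $e_0$.

Let $t\ge1$. Let $\Lambda_\sigma^p\subset\bigwedge^p\mathfrak u_Q^*$ be the subspace killed by any $m+1$ contractions from $\langle\sigma\rangle$. Then
$$\Lambda^p_\sigma=0\quad\text{if}\quad\operatorname{codim}\sigma<p-m.$$

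As in (7.1), $Y_t'(T)$ consists of equivariant families of forms on $C_Q$, indexed by chains in $\Sigma_Q$. In the coefficients, $\bigwedge^*\mathfrak u_Q^*$ is replaced by $\Lambda^*_{\sigma_0}$. The Hermitian factor acts trivially on $\mathfrak u_Q$. So the $d_t$-cohomology of $Y_t'/\tau^t_kY_t'$ is
$$\bigoplus_Q\ \bigoplus_{e>k,\ p}\Bigl(\prod_{\underline\sigma\subset\Sigma_Q}\Omega^*(C_Q)\otimes E_{e,p}\otimes\Lambda^p_{\sigma_0}\Bigr)^{\Delta_Q},$$
where $E_{e,p}$ does not depend on $\underline\sigma$. The factor $E_{e,p}\otimes\Lambda^p_{\sigma_0}$ has $e_t$-degree $e$ and total degree $e-p$.

We claim that the $\delta$-cohomology vanishes in simplicial degrees below $p-m$. By partitions of unity on $\Delta_Q\backslash C_Q$, we may ignore the invariants. Filter by $\dim\sigma_0$. The chains starting at $\sigma$ compute the reduced cohomology of the poset $\{\sigma'\in\Sigma_Q:\sigma'\supsetneq\sigma\}$, shifted by one. This is the poset of nonzero cones of a fan with convex support in $\mathfrak u_Q/\langle\sigma\rangle$.

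If $\sigma$ lies in the boundary of $C_Q$, the support lies in a half-space and is not contained in its wall. The poset is then contractible. If $\sigma$ meets $C_Q$, the fan is complete, and the contribution lies in degree $\operatorname{codim}\sigma$. This proves the claim.

All cohomology therefore has total degree at least $(e-p)+(p-m)>k-m=n$. ∎

### Conclusion

We have morphisms of graded diagrams
$$T\longrightarrow\Omega\longleftarrow C(\mathcal A)\longrightarrow C(D).$$
Lemmas 8–10 give $W^{\mathrm{Del}}_kH^n\subset W_k^SH^n$ for $k\ge n$. For $k<n$ the left side is zero.

For the Hodge filtration we use Su's theorem [Su]. It says that forms whose derivatives all have moderate growth give a Dolbeault resolution of the canonical extension of an automorphic vector bundle. It also says that the automorphic forms give a quasi-isomorphic subcomplex. Apply this to the bundles $\Omega^p_X$, whose canonical extensions are the sheaves of logarithmic forms. It follows that $(C(\mathcal A_\emptyset),F_S)$ is filtered quasi-isomorphic to the complex computing logarithmic de Rham cohomology. So $F_S$ is Deligne's Hodge filtration.

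The identity is therefore a morphism from Deligne's mixed Hodge structure to $(W^S,F_S)$, and hence an isomorphism. By §6, $(W^S,F_S)$ is the total structure. Uniqueness follows from [BHK, §4]. ∎

## 8. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* Each component of $\mathrm{Sh}(\mathbb C)$ is the quotient, by a finite group, of a product of varieties as in Theorem 1. These varieties belong to totally real fields $L'\supset L$.

Let $S'$ be the set of real places of such a field. Restrict its plectic structure along the diagonal map $\mathcal G^S\to\mathcal G^{S'}$. Then take the tensor product over the factors, and the invariants under the finite group. These operations commute with passing to the total structure. The canonicity proved in §6 shows that the result is independent of the covering and is preserved by Hecke correspondences. ∎

*Proof of Corollary 3.* Here $G'=SL_2$ and $r=1$. At each place $v$, the grading $e_1$ takes only the values $0$ and $2$. Lemma 5 excludes the value $0$ from the cohomology of $\mathrm{gr}_1D$. So the quotient of $H^n$ by the image of $L^2$-cohomology has plectic weight $(2,\dots,2)$. On $L^2$-cohomology the plectic weight is the multidegree, whose entries are at most $2$.

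It follows that $W_{\underline k}=H^n$ if all $k_v\ge2$. Otherwise, $W_{\underline k}$ is the image of the part of $L^2$-cohomology of multidegree at most $\underline k$.

In [Wu, §4.3], the partial Frobenius weights are shown to equal the multidegrees on intersection cohomology, which is $L^2$-cohomology. On the quotient they are shown to be $(2,\dots,2)$. Wu's filtration is a sum of generalized eigenspaces, so it has the same description. ∎
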